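# Equivalence of Deterministic Pushdown Transducers is Elementary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that two deterministic pushdown transducers that compute different functions already disagree on a word whose length is at most fourfold exponential in their size. Their equivalence problem, decidable by a 1999 theorem of Sénizergues, is therefore elementary, and in particular not Tower-hard. The bound does not depend on the outputs. It holds more generally for deterministic pushdown automata weighted by invertible triangular matrices over any field.

**Key Words.** Pushdown transducer, equivalence problem, fast-growing complexity, test set

## 1. Introduction

A non-elementary upper bound may describe a problem, or only the algorithm we happen to have for it. The fast-growing classes of Schmitz [12] let us ask which is the case: a problem in Tower might be Tower-complete, or it might lie in the strictly smaller class Elem of elementary problems. Many large upper bounds from logic and verification have been matched by lower bounds. Those for deterministic pushdown machines have not.

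*Pushdown Equivalences.* Sénizergues [14] proved that language equivalence of deterministic pushdown automata (DPDA) is decidable. Stirling [16] gave a primitive recursive algorithm, which Jančar [8] placed in Tower. The only known lower bound is P-hardness. Much better upper bounds hold for subclasses, such as finite-turn [15] and one-counter automata [3].

The general bounds depend on the length of words that avoid Zimin patterns. Carayol and Göller [4] proved that this length is non-elementary, so a finer count of such words cannot remove the tower. With nondeterminism, high complexity is unavoidable: bisimilarity of first-order grammars is Ackermann-complete [9].

Deterministic pushdown *transducers* also write output. They are the classical model of one-pass syntax-directed translation [1]. Comparing two of them involves a third unbounded object besides the two stacks, namely the delay between their outputs. Sénizergues [13] showed that their equivalence is decidable, even for outputs in a linear group. We know of no published bound on its complexity.

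*Our Contribution.* We prove that transducer equivalence is elementary, by bounding the length of a shortest counterexample (Theorem 2.1 and Corollary 2.2). No restriction is placed on ε-rules. Language equivalence is the special case of empty outputs.

The proof decomposes a counterexample into reusable pieces, stored in a *library* (Section 3). Three ideas keep the library small (Section 4).

- Each piece has a *rank*, and new pieces are always attached at a point of maximal rank. A subproblem is then named by an earlier piece and two positions in it. The number of subproblems thus grows polynomially from one rank to the next, where enumerating stack contents would cost an exponential.
- Output delays are left out of these names and treated as parameters. However deeply they are nested, the delays that arise span a space of functions of bounded dimension.
- A dimension argument over a division ring then shows that a few pieces serve all instances of a subproblem, whatever the delay and the rest of the stack.

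The normal form and the dimension argument are proved in Appendix A.

## 2. Transducers and Triangular Weights

### 2.1. Deterministic Pushdown Transducers

A *deterministic pushdown transducer* (DPDT) is a DPDA, with ε-rules and acceptance by final state, whose rules write output words. Its output on an accepted word $w$ is what it has written up to the first accepting configuration reached after reading $w$.

We allow writing on both sides of a cursor. Each rule carries a pair of words, and a run with pairs $(l_1,r_1),\dots,(l_m,r_m)$ outputs $l_1\cdots l_m r_m\cdots r_1$. In ordinary transducers every $r_i$ is empty.

**DPDT-Eq** (Transducer Equivalence)
**instance:** Two DPDTs.
**question:** Do they compute the same partial function?

### 2.2. Triangular Automata

Fix a field $K$, a dimension $d\ge1$, and a nonzero vector $v_0\in K^d$. Let $B$ be the group of invertible upper triangular $d\times d$ matrices over $K$.

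A *triangular automaton* has states $Q$, an input alphabet $\Sigma$, a stack alphabet $\Gamma$, and a bound $h\geq1$. Stacks are written with their top on the left. Each *head* $pA\in Q\times\Gamma$ is of one of two kinds:

- it is *unstable* and has a single rule $pA\xrightarrow{\varepsilon}q$, or
- it is *stable* and has exactly one rule $pA\xrightarrow{a}q\alpha$ for each $a\in\Sigma$, with $|\alpha|\le h$.

Every rule has a *weight* in $B$. The weight of a run is the product of the weights of its rules, from left to right. A configuration accepts by empty stack. It computes the function that maps a word accepted with weight $g$ to $gv_0\neq0$, and a rejected word to $0$.

The *size* of the automaton is $n=|Q|+|\Sigma|+|\Gamma|+h+d$. Write $\exp_0(x)=x$ and $\exp_{i+1}(x)=2^{\exp_i(x)}$. All polynomials written $\mathrm{poly}(n)$ are independent of $K$ and of the weights.

**Theorem 2.1.** *If two stable heads of a triangular automaton of size $n$ compute different functions, then they differ on a word of length at most $\exp_4(\mathrm{poly}(n))$.*

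**Corollary 2.2.** *Two inequivalent DPDTs differ on a word of length at most $\exp_4(\mathrm{poly}(n))$, where $n$ is the size of the underlying DPDAs. Hence DPDT-Eq is in co-4-NExpTime, and it is not Tower-hard under elementary reductions.*

*Proof.* Take the output letters to be the nonzero digits in some base $b$. Let $\mathrm{val}(y_1\cdots y_m)=\sum_i y_ib^{i-1}$ and $e(y)=(\mathrm{val}(y),b^{|y|},1)^\top$, so that $e$ is injective. Over $K=\mathbb Q$, give a rule with output $(l,r)$ the weight
$$g_{l,r}=\begin{pmatrix}b^{|l|}&b^{|l|}\mathrm{val}(r)&\mathrm{val}(l)\\0&b^{|l|+|r|}&0\\0&0&1\end{pmatrix}.$$
Then $g_{l,r}\,e(y)=e(lyr)$. With $v_0=e(\varepsilon)$, a run with output $y$ has value $e(y)$. The length bound follows from Lemma A.1 and Theorem 2.1.

To check inequivalence, guess the word and run both transducers. An accepting run of a DPDA on $w$ has at most $2^{\mathrm{poly}(n)}(|w|+1)$ steps, so this takes fourfold exponential time. Finally, Elem is closed under elementary reductions and strictly contained in Tower [12]. ∎

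Since the bound ignores the outputs, the words up to that length form a *test set* for every pair of transducers built on two given DPDAs. Test sets for morphisms on a single context-free language are classical [2, 11]; here the two machines may use their stacks in unrelated ways. Two-sided output also lets us decide whether one ordinary DPDT computes the mirror image of another. With $d\le2$, Theorem 2.1 covers products of probabilities, sums of costs, and discounted sums.

### 2.3. Series and Shapes

Fix a triangular automaton until the end of Section 4.

#### 2.3.1. Series

Let $\mathbb S=K\langle\!\langle\Sigma\rangle\!\rangle$ be the ring of noncommutative power series. For a series or a vector of series $f$, let $\operatorname{ord}f$ be the least length of a word in its support, with $\operatorname{ord}0=\infty$. Let $(u^{-1}f)(y)=f(uy)$.

Order $\Sigma^*$ first by length and then lexicographically. The *least word* of $f\ne0$ is the least word of its support. If $uy$ is the least word of $f$, then $y$ is the least word of $u^{-1}f$. Multiplying a vector by an element of $B$ does not change its support.

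Let $[p\alpha q]\in\mathbb S^{d\times d}$ be the sum of the terms $g\,w$ such that $p\alpha$ empties its stack in state $q$ on reading $w$, with weight $g$. As $q$ varies, the supports of these series are disjoint, and their union is prefix-free.

A *tail* is a tuple $T=(T_q)_{q\in Q}$ of vectors in $\mathbb S^d$. Stacks act on tails by
$$(\alpha T)_p=\sum_q[p\alpha q]\,T_q,\qquad\text{so that}\qquad(\alpha\beta)T=\alpha(\beta T).$$
If $T^0$ is the constant tail $T^0_q=v_0$, then $(\alpha T^0)_p$ is the function computed by $p\alpha$.

#### 2.3.2. Terms

A *term* is one of the following:

- a configuration $p\alpha$ with a stable head, whose value at $T$ is $(\alpha T)_p$;
- an *entry* $\langle q,u\rangle$ with $u\in\Sigma^*$, whose value at $T$ is $u^{-1}T_q$.

Values of terms of the first kind have no constant coefficient.

Run any configuration $p\alpha$ on a word $u$, applying ε-rules as long as possible. Let $p\alpha\cdot u$ be the configuration reached, or the entry $\langle q,u'\rangle$ if the stack is emptied in state $q$ with the suffix $u'$ unread. If $g$ is the weight of this run, then for all $T$,
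$$u^{-1}(\alpha T)_p=g\;(p\alpha\cdot u)(T).\tag{1}$$

#### 2.3.3. Exit Words

When $[pAq]\ne0$, its least word $w_{pAq}$ is an *exit word* of $pA$. Let $g_{pAq}\in B$ be its coefficient. A smallest derivation tree for such a word repeats no triple along a branch. Exit words thus have length at most $M=(h+1)^{|Q|^2|\Gamma|}$.

Let $\mathcal W$ consist of $\varepsilon$ and all exit words, and let $U$ be the set of suffixes of words in $\Sigma\mathcal W^h$. Note that $\mathcal W\subseteq U$. Put
$$\lambda=hM+1,\qquad H=h(\lambda+M)+1,\qquad\kappa=|Q|\,|U|.$$
Words in $U$ have length at most $\lambda$, and all three constants are at most $2^{\mathrm{poly}(n)}$. From now on entries have $u\in U$, so there are $\kappa$ of them.

#### 2.3.4. Shapes

For a stable head $pA$, define a $K$-linear operator on $\mathbb S^d$ by
$$\Pi_{pA}f=f-\sum_{q\,:\,[pAq]\neq0}[pAq]\;g_{pAq}^{-1}\;(w_{pAq}^{-1}f).$$
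The equation $\Pi_{pA}f=0$ says that $f$ behaves like $pA$ on top of some tail, without naming that tail.

**Lemma 2.3.** *Let $pA$ be stable.*

1. *$\Pi_{pA}\big((AV)_p\big)=0$ for every tail $V$.*
2. *$\operatorname{ord}\Pi_{pA}f\ge\operatorname{ord}f$. Equality holds if $f\neq0$ and no exit word of $pA$ is a prefix of the least word of $f$.*

*Proof.* By prefix-freeness, $w_{pAq}^{-1}(AV)_p=g_{pAq}V_q$, which gives (1).

For (2), a word in the support of $\Pi_{pA}f-f$ has the form $uy$, with $u$ in the support of some $[pAq]$ and $w_{pAq}y$ in the support of $f$. If $w$ is the least word of $f$, then $w\le w_{pAq}y\le uy$. Thus $uy\ge w$, and $uy=w$ forces $w=w_{pAq}y$. ∎

## 3. Libraries

A *goal* will be a statement about the top of a stack over an unknown tail. A *result* of the goal will be a consequence of this statement, obtained by running the automaton until it reaches the tail. Results are constructed one at a time, each from earlier ones.

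### 3.1. Scalars

Delays between outputs are represented by parameters $c=(c_1,\dots,c_k)\in B^k$. Let $\mathcal C_k$ be the group of maps $B^k\to B$, under pointwise multiplication, generated by the constant maps and the maps $c\mapsto c_i^{-1}gc_i$ for $g\in B$. Let $\mathcal P_k$ consist of $\mathcal C_k$ and the maps $c\mapsto gc_ig'$ for $g,g'\in B$.

**Lemma 3.1.**

1. *Let $\theta\in(\mathcal P_k)^l$. If $\delta\in\mathcal C_l$, then $\delta\circ\theta\in\mathcal C_k$. If $\delta\in\mathcal P_l$, then $\delta\circ\theta\in\mathcal P_k$.*
2. *The matrix coefficients of all the maps in $\mathcal P_k$ span a $K$-vector space of dimension at most $(3kd^4)^d$.*

*Proof.* For (1), it suffices to see that $\theta_i^{-1}g\theta_i\in\mathcal C_k$ and $g\theta_ig'\in\mathcal P_k$. Both are immediate for either form of $\theta_i$.

For (2), let $\mathcal E$ consist of the constant $1$, the coefficients of each $c_i$, and the products of a coefficient of $c_i^{-1}$ with a coefficient of $c_i$. Then $|\mathcal E|\le3kd^4$.

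Consider the maps into $B$ that have a constant diagonal and whose $(a,b)$ coefficient, for $a<b$, is a linear combination of products of $b-a$ elements of $\mathcal E$. They are closed under multiplication. They are also closed under inversion, since $(1-N)^{-1}=1+N+\dots+N^{d-1}$ for strictly upper triangular $N$. They include the generators of $\mathcal C_k$, because $c_i^{-1}gc_i$ has the same diagonal as $g$.

Hence every coefficient of a map in $\mathcal P_k$ is a linear combination of products of $d$ elements of $\mathcal E$. ∎

### 3.2. Goals, Marks, and Results

Suppose that a finite sequence of results has been constructed. Each has a *rank* and a *loss*. Some are *proper*, and a proper result $R$ has an entry and a stack $Y(R)$. We now describe how to construct one more.

#### 3.2.1. Goals

A *goal* is a triple $G=(P,pA,rW)$, where

- the *parent* $P$ is a proper result, or the symbol $\bot$ of rank $0$;
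- $pA$ is a stable head;
- $rW$ is a configuration with a stable head and $W\in\Gamma^+$.

The goal has rank $k=\operatorname{rank}(P)+1$, and so do its results. Its *ancestors* are $P$, the parent of the goal of $P$, and so on. They form a sequence $P_1,\dots,P_{k-1}$, where $P_j$ has rank $j$ and uses the parameters $c_1,\dots,c_j$. The *fact of $G$* is the expression $\Pi_{pA}(c_k\,rW)$, to be evaluated at $c\in B^k$ and a tail $T$.

The following notions are relative to such a goal $G$.

#### 3.2.2. Marks and Positions

A *mark* is a pair $(R,\theta)$, where $R$ is a proper result of some rank $l$ and $\theta\in(\mathcal P_k)^l$. Its rank is $l$. Marks are used as extra stack letters. They are popped silently when they reach the top, so they do not affect values. We write $\overline Z$ for $Z$ with its marks erased.

The stack $Y(R)$ will start with a letter of $\Gamma$, end with a mark of $R$, and possibly contain other marks. Write $Y(R)[\theta]$ for this stack with the maps in all its marks composed with $\theta$.

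- A *piece* is a nonempty suffix of some $Y(R)[\theta]$. It therefore ends with a mark of $R$.
- A *pile* is a word $Z_j\cdots Z_1F$ with $j\ge0$. Here $F$ is a possibly empty suffix of $W$, each $Z_i$ is a piece, and **the last mark of each $Z_i$ has a greater rank than every mark to its right**.
- A *position* is a configuration $r'\gamma S$ with a stable head, where $\gamma\in\Gamma^+$, $|\gamma|\le H$, and $S$ is a pile.

A suffix of a pile is a pile. Consequently:

> (∗) If $S$ is a pile and $u\in U$, then $qS\cdot u$ is an entry, or a position with $|\gamma|\le h\lambda+1$.

#### 3.2.3. Admissible Goals

A goal is *admissible* if it has one of the following two forms, where $\gamma\in\Gamma^+$ and $|\gamma|\le H$:

- $(\bot,pA,r\gamma)$;
- $(P,pA,r\gamma\overline{Z'})$, where some stack $Y(R)$ has a suffix $Z'\,(P,\theta)\,Z''$ in which no mark has a greater rank than $P$.

#### 3.2.4. Facts

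With $s$ and $t$ ranging over positions and entries, a *fact* is

- a *pair* $s-\delta t$ with $\delta\in\mathcal C_k$, or
- a *shape* $\Pi_{p'A'}(\delta t)$ with $\delta\in\mathcal P_k$ and $p'A'$ stable.

At $(c,T)$ a fact has a value in $\mathbb S^d$, and hence an order. We freely exchange the two sides of a pair, and rewrite $\delta s-\delta't$ as $s-\delta^{-1}\delta't$. Neither operation changes the support.

A fact is *terminal* in two cases:

- all its terms are entries, or
- it is a pair $\langle q,u\rangle-\delta\,r'Y_0$, where $r'Y_0$ is a position and $\langle q,u\rangle$ is not the entry of an ancestor.

### 3.3. Derivations

A *derivation* for $G$ applies the rule Start and then any of the other four rules below, until it reaches a terminal fact. Each step has a *loss*. A step is allowed only if the terms it produces are positions or entries. Lemma 3.1(1) ensures that the scalars produced are in the required classes.

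**Start.** Choose a rule $pA\xrightarrow{a}p_0A_1\cdots A_j$, a number $0\le i\le j$, and exit words forming
$$u=a\,w_{p_0A_1p_1}\cdots w_{p_{i-1}A_ip_i}\in U.$$
This word leads from $pA$ to $p_iA_{i+1}\cdots A_j$, with some weight $g_u$. Let $t=rW\cdot u$, with weight $g$.

- If $i<j$ and $p_iA_{i+1}$ is stable, derive $\Pi_{p_iA_{i+1}}(g_u^{-1}c_kg\,t)$.
- If $i=j$, let $t'=rW\cdot w_{pAp_j}$, with weight $g'$, and derive $t-g^{-1}\big(c_k^{-1}g_ug_{pAp_j}^{-1}c_k\big)g'\,t'$.

The loss is $|u|\ge1$.

**Read.** From a pair of positions and a letter $a$, derive the pair obtained by applying $a^{-1}$ and using (1). The loss is $1$.

**Shape.** From a pair of positions $s-\delta t$, where $s$ has head $p'A'$, derive $\Pi_{p'A'}(\delta t)$. The loss is $0$.

**Redirect.** Consider a pair $\langle q,u\rangle-\delta t$, where $t$ is a position and some ancestor $P_j$ has the terminal fact $\langle q,u\rangle-\delta_j\,r'Y_0$. Derive $\delta_j\,r'Y(P_j)-\delta t$. The loss is $0$.

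**Call.** Consider a shape $\Pi_{p'A'}(\delta\,r'\gamma S)$ on a position.

- If $S$ has no mark, put $P'=\bot$, $Z'=\varepsilon$, $\beta=S$, and $\theta=(\delta)$.
- Otherwise, the leftmost piece of $S$ contains a mark $(P',\theta')$ whose rank is maximal in $S$. Write $S=Z'\,(P',\theta')\,\beta$ and put $\theta=(\theta',\delta)$.

In both cases $G'=(P',p'A',r'\gamma\overline{Z'})$ is an admissible goal. Its fact, evaluated at $(\theta(c),\beta T)$, has the same value as the current fact at $(c,T)$.

Choose a result $R'$ of $G'$, and derive its terminal fact evaluated at $(\theta(c),\beta T)$. That is:

- compose its scalars with $\theta$;
- replace each entry $\langle q,u\rangle$ by the term $q\beta\cdot u$, multiplied by its weight;
- if $R'$ is proper, replace its position $r''Y_0$ by $r''\,Y(R')[\theta]\,\beta$.

The loss is that of $R'$.

The terms produced by Start, Redirect, and Call are always positions or entries. For the terms obtained by running the automaton, this is (∗). For $r'Y(P_j)$ and $r''Y(R')[\theta]\beta$, take $\gamma$ to be the top letter, and note that $R'$ has a greater rank than every mark in $\beta$.

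A *result* $R$ of $G$ is a derivation for $G$. Its loss $\nu(R)\ge1$ is the sum of the losses of its steps. It is *proper* if its terminal fact has the second form, $\langle q,u\rangle-\delta\,r'Y_0$. Its entry is then $\langle q,u\rangle$, and its stack is
$$Y(R)=Y_0\,\big(R,(c_1,\dots,c_k)\big).$$
A proper result and its ancestors have distinct entries. **Proper results thus have rank at most $\kappa$, and all results have rank at most $\kappa+1$.**

### 3.4. Soundness

A mark records that a relation holds, up to some order, for the stack below it. We make this precise by induction over the sequence of results.

A stack is *$e$-valid* at $(c,T)$ if, for each of its suffixes $(R,\theta)\,\beta$, the result $R$ is $e$-valid at $(\theta(c),\beta T)$. A proper result $R$ of rank $k$ is *$e$-valid* at $(c,T)$ if

- its terminal fact $\langle q,u\rangle-\delta\,r'Y_0$ has order at least $e$ there;
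- the stack $Y_0$ is $e$-valid there;
- its parent is $e$-valid at $(c_1,\dots,c_{k-1},T)$.

The symbol $\bot$ is always valid. Validity is preserved when $e$ decreases.

**Lemma 3.2.** *Suppose that at $(c,T)$ the fact of $G$ has order at least $e$ and the parent of $G$ is $e$-valid. After any initial part of a derivation with total loss $\nu$, the current fact has order at least $e-\nu$, and the stacks of its positions are $(e-\nu)$-valid. In particular, a proper result $R$ of $G$ is $(e-\nu(R))$-valid.*

*Proof.* We use induction over the sequence of results, and then over the derivation.

For Start, let $N$ be the value of $rW$. Let $V_q=g_{pAq}^{-1}c_k(w_{pAq}^{-1}N)$, or $V_q=0$ if there is no such exit word. The fact of $G$ has value $f=c_kN-(AV)_p$, and
$$u^{-1}f=c_kg\,t-g_u\,(A_{i+1}\cdots A_jV)_{p_i}.\tag{2}$$
If $i=j$, the derived pair equals $(c_kg)^{-1}u^{-1}f$. If $i<j$, the derived shape equals $\Pi_{p_iA_{i+1}}(g_u^{-1}u^{-1}f)$ by Lemma 2.3(1). Its order is thus at least $e-|u|$ in both cases, and no marks are present.

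Read lowers the order by at most one. Shape does not lower it, by Lemma 2.3. Any marks kept by these steps retain the stack below them.

For Redirect, the ancestor $P_j$ is $e$-valid. The step changes the value by a series of order at least $e$, and the new stack $Y(P_j)$ is $e$-valid.

For Call, $P'$ is $(e-\nu)$-valid at the required point, because it is $\bot$ or marks the current stack. Apply the induction hypothesis to $R'$ at $(\theta(c),\beta T)$. It gives the bound on the order and the validity of the marks in $Y(R')[\theta]$. The marks in $\beta$ stay valid. ∎

### 3.5. Completeness

An *instance of order $e<\infty$* is a triple $(G,c,T)$ such that, at $(c,T)$, the fact of $G$ has order exactly $e$ and the parent of $G$ is $e$-valid.

A result $R$ of $G$ *covers* this instance if its terminal fact has order exactly $e-\nu(R)$ there. It is *tight* on the instance if, after every initial part with loss $\nu$, the current fact has order exactly $e-\nu$.

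**Lemma 3.3.** *Let $(G,c,T)$ be an instance of order $e$. Suppose that every instance of an admissible goal with order less than $e$ is covered by one of the results constructed so far. Then some derivation for $G$ is tight on $(G,c,T)$.*

*Proof.* Let $w$ be the least word of the fact of $G$. It is nonempty, since $pA$ and the head of $rW$ are stable. Apply Start with the first letter of $w$, with $u$ a prefix of $w$, and with $i$ maximal.

If $i<j$, then by maximality no exit word of $p_iA_{i+1}$ is a prefix of $u^{-1}w$. In particular this head is stable, since an unstable head has the exit word $\varepsilon$. By (2) and Lemma 2.3, the derived fact has order exactly $e-|u|$, whether $i<j$ or $i=j$.

From now on the total loss $\nu$ is at least $1$. A non-terminal fact has one of three forms.

(a) *A shape on a position.* By Lemma 3.2, $(G',\theta(c),\beta T)$ is an instance of order $e-\nu<e$. Apply Call with a result that covers it.

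(b) *A pair of a position and the entry of an ancestor.* Apply Redirect. The value changes by a series of order at least $e>e-\nu$, so its least word is unchanged.

(c) *A pair of positions.* Its least word $y$ is nonempty. If one of the two heads has no exit word that is a prefix of $y$, apply Shape with that head; the order is unchanged by Lemma 2.3. Otherwise, apply Read with the first letter of $y$.

We must check that Read produces positions or entries. A maximal sequence of Read and Redirect steps follows one fixed word. Consider one side of the pair, from the beginning of this sequence or from its latest redirection. By (∗), its stack at that time is $\gamma_0S$, with $S$ a pile and $|\gamma_0|\le h\lambda+1$.

Let $A'$ be the lowest letter of $\gamma_0S$ that has been on top at a Read step. At that step, an exit word of the head was a prefix of the remaining word. Hence $A'$ is removed within $M$ letters, and is meanwhile replaced by at most $hM$ stack letters. The current stack therefore consists of at most $h\lambda+1+hM=H$ letters of $\Gamma$ on top of a suffix of $S$, as required. If it is empty, we get an entry $\langle q,\varepsilon\rangle$.

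Each step is tight. No three consecutive steps have loss zero, because a Redirect is followed by Read or Shape, and a Shape by Call. As orders are nonnegative, the derivation ends. ∎

A *library* is a finite sequence of results such that, for each result $R$ in it:

1. the goal of $R$ is admissible with respect to the earlier results, and its derivation uses only those;
2. $R$ is tight on some instance, called its *witness*, that no earlier result covers.

## 4. The Size of a Library

We now bound the number of results in an arbitrary library, the lengths of their stacks, and their losses.

### 4.1. Results per Goal

Let $D=(3(\kappa+1)d^4)^d\cdot d\,\kappa\,|\mathcal W|$, which is at most $2^{\mathrm{poly}(n)}$.

**Lemma 4.1.** *A library contains at most $D$ results of any one goal.*

*Proof.* Let the goal have rank $k\le\kappa+1$. Choose a basis of the space in Lemma 3.1(2). Let $X(c,T)$ be the column of all series $\varphi(c)\,z$, where $\varphi$ is in this basis and $z$ is a component of some $(uw)^{-1}T_q$, with $q\in Q$, $u\in U$, and $w\in\mathcal W$. This column has at most $D$ coordinates.

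Each component of a terminal fact can be written $\rho\,X(c,T)$, for a row $\rho$ over $\mathbb S$ that depends on neither $c$ nor $T$.

Let $R_1,\dots,R_m$ be the results of the goal, in library order, with losses $\nu_j$. Let the witness of $R_i$ have order $e_i$ and column $X_i$. For each $j$, choose the row $\rho_j$ of a component that attains the order of the terminal fact of $R_j$ on its own witness. Then
$$\operatorname{ord}(\rho_jX_i)\ge e_i-\nu_j\qquad\text{for all }i,j$$
by Lemma 3.2. Equality holds for $j=i$. The inequality is strict for $j<i$, since $R_j$ does not cover the witness of $R_i$. Lemma A.2 gives $m\le D$. ∎

### 4.2. Counting by Rank

**Proposition 4.2.** *There is a bound $L\le\exp_3(\mathrm{poly}(n))$ such that every library has at most $L$ results, and every stack $Y(R)$ in it has length at most $L$.*

*Proof.* Let $N_k$ be the number of results of rank at most $k$. Let $\ell_k$ be the greatest length of a suffix of some $Y(R)$ in which all marks have rank at most $k$. Then $N_0=\ell_0=0$. Put $C_0=|Q|^2|\Gamma|(|\Gamma|+1)^H$, and let $0\le k\le\kappa$.

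*Results.* Consider an admissible goal of rank at most $k+1$. It is determined by $pA$, $r$, $\gamma$, and, unless its parent is $\bot$, by a suffix $Z'(P,\theta)Z''$ of some $Y(R)$ with a distinguished mark. All marks in this suffix have rank at most $k$, including the last one, which is a mark of $R$. There are at most $N_k$ choices for $R$, and at most $\ell_k$ choices for each of the suffix and the mark. By Lemma 4.1,
$$N_{k+1}\le DC_0\,(1+N_k\ell_k^2).\tag{3}$$
Moreover, the stack $W$ of such a goal has length at most $H+\ell_k$.

*Stacks.* For a proper result $R$, let $\ell(R)$ be the length of the longest suffix of $Y(R)$ whose marks have rank at most $k+1$. It is zero unless $R$ has rank at most $k+1$. In that case, write
$$Y(R)=\gamma\,Z_j\cdots Z_1\,F\,\big(R,(c_1,c_2,\dots)\big),$$
where $|\gamma|\le H$ and $|F|\le H+\ell_k$.

If the suffix meets no piece, its length is at most $2H+\ell_k+1$. Otherwise, let $Z_i$ be the leftmost piece it meets, and let $R^-$ be the result in the last mark of $Z_i$. Then $R^-$ is earlier than $R$ and has rank at most $k+1$. The part of the suffix in $Z_i$ has length at most $\ell(R^-)$.

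By the definition of a pile, all marks in $Z_{i-1},\dots,Z_1$ have rank at most $k$. So there are at most $k$ of these pieces, each of length at most $\ell_k$. Therefore
$$\ell(R)\le\ell(R^-)+2H+1+(k+1)\ell_k.$$
The chain $R,R^-,R^{--},\dots$ has at most $N_{k+1}$ members, so
$$\ell_{k+1}\le N_{k+1}\big(2H+1+(k+1)\ell_k\big).\tag{4}$$

*The recurrence.* Put $x_k=\max(1,N_k,\ell_k)$ and $C=2DC_0(2H+\kappa+2)$. By (3) and (4), $x_{k+1}\le Cx_k^4$, and hence $x_k\le C^{4^k}$. Take $L=C^{4^{\kappa+1}}$. Since $\kappa$ is at most exponential in $\mathrm{poly}(n)$ and $C$ is at most doubly exponential, $L$ is at most triply exponential. ∎

### 4.3. Losses

**Proposition 4.3.** *Every result in a library has loss at most $\exp_4(\mathrm{poly}(n))$.*

*Proof.* Fix a result and its witness $(G,c,T)$. The *skeleton* of a term or fact is obtained by forgetting its scalars and the maps $\theta$ in its marks. The value of a term depends only on its skeleton.

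A pile has at most $\kappa$ pieces, and the skeleton of a piece is given by a result and a length. The number of skeletons of terms is therefore at most
$$E=\kappa+|Q|\,(|\Gamma|+1)^H\,(H+L+1)\,(L^2+1)^\kappa\le\exp_3(\mathrm{poly}(n)).$$
Facts have at most $E^2+|Q||\Gamma|E$ skeletons.

At $(c,T)$, the facts with a given skeleton take their values in a $K$-vector space of dimension at most $d^2+1$. Nonzero vectors of series with pairwise distinct orders are linearly independent. By tightness, every step with positive loss produces a fact of a new order. So there are at most
$$J=(d^2+1)(E^2+|Q||\Gamma|E)$$
such steps.

The loss of a step is at most $\lambda$, or is the loss of an earlier result. By induction, the $i$th result has loss at most $\lambda J^i\le\lambda J^L$. ∎

### 4.4. Proof of Theorem 2.1

The empty sequence is a library, and libraries have bounded length by Proposition 4.2. Fix a library of maximal length.

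This library covers every instance of every admissible goal. Otherwise, take an uncovered one of least order. Lemma 3.3 provides a derivation that is tight on it, and appending this derivation gives a longer library.

Let the stable heads $p_1A_1$ and $p_2A_2$ compute $f_1\ne f_2$, and let $w$ be the least word of $f_2-f_1$.

Suppose first that an exit word $w'$ of $p_1A_1$ is a prefix of $w$. If $w'\ne w$, then $f_2(w')=f_1(w')\ne0$. Both heads then accept $w'$, so neither accepts $w$, a contradiction. Hence $|w|=|w'|\le M$.

Otherwise, Lemma 2.3 shows that $\Pi_{p_1A_1}f_2=\Pi_{p_1A_1}(f_2-f_1)$ has order $|w|$. Thus the admissible goal $(\bot,p_1A_1,p_2A_2)$, with $c_1$ the identity matrix and the tail $T^0$, is an instance of order $|w|$. Some result $R$ covers it. So $|w|=\nu(R)+e'$, where $e'<\infty$ is the order of the terminal fact of $R$.

At $T^0$, every entry has a constant value, possibly zero, and the operators $\Pi$ fix constants. Hence $e'=0$, unless the terminal fact is $\langle q,u\rangle-\delta\,r'Y_0$ with an entry of value zero. In that case, $e'$ is the length of a shortest word accepted by $r'Y_0$, which is at most $M|Y_0|\le ML$. Propositions 4.2 and 4.3 give $|w|\le\exp_4(\mathrm{poly}(n))$. ∎

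### 4.5. Discussion

Several ingredients come from earlier work.

- Replacing the lower part of one stack by residuals of the other goes back to Valiant [17]. It is the *balancing* step of [14, 16, 7], and Lemma 2.3 expresses it as a linear projection.
- Linear algebra over series is central to Sénizergues' proofs [13, 14].
- Redirect is a form of the variable elimination used in [16, 7].
- Harju and Karhumäki [6] used division rings to bound counterexamples for multitape automata. Lemma A.2 uses their embedding technique, and plays the role that the extension theorem plays in [16] and the subwords lemma in [15].

The differences lie in the marks and in the treatment of delays. Earlier bounds wait for an arbitrary pair of stack tops to repeat, which costs one exponential for each eliminated variable. Calling at a mark of maximal rank ensures that the top is always a factor of a single earlier result, up to a bounded number of letters. This gives the polynomial recurrence (3)–(4). Lemma 3.1 then lets a single list of results serve infinitely many delays.

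## 5. Concluding Remarks

Equivalence of deterministic pushdown transducers needs none of the fast-growing classes: it lies in Elem. We do not claim that four exponentials are necessary, and we have no lower bound beyond P-hardness. The exact complexity remains open.

Triangularity was used only in Lemma 3.1(2). That lemma fails for arbitrary matrix groups, where nested conjugations have unbounded degree. In particular, our proof does not cover outputs in a free group, although that case is decidable [13]. It would be interesting to know whether it is elementary too.

## Appendix A. Technical Lemmas

### A.1. Normal Form

The following construction is standard. We include it to keep track of weights and sizes.

**Lemma A.1.** *Given two DPDAs whose rules have weights in $B$, there is a triangular automaton with two stable heads such that the $i$th head accepts exactly the words $w\#$ with $w$ accepted by the $i$th DPDA, with the same weights. Here $\#$ is a new letter. The size of the automaton is polynomial in $d$ and the sizes of the DPDAs, and does not depend on the weights.*

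*Proof.* Add a bottom symbol to each DPDA, and let it read the next letter into its control state before simulating any rule. On an ordinary letter, it simulates the ε-rules and then the rule for that letter. On $\#$, it simulates ε-rules up to the first accepting state, and then erases the stack. New rules have the identity as weight. All missing cases go to a sink state that reads every letter without popping.

Each head now has either one rule per letter or a single ε-rule. For a head $pA$ of the second kind, consider the maximal ε-run from $pA$.

- If the run is infinite, send $pA$ to the sink on every letter.
- If it empties the stack, replace it by one popping rule carrying its total weight.
- Otherwise it stops in a configuration $q\alpha$. For each letter, give $pA$ the composition of this run with the corresponding rule of $q\alpha$.

In the last case $\alpha$ has polynomial length. Indeed, consider the configurations of the run below whose height the stack never later falls. They have distinct heads, as otherwise the run would be infinite. Consecutive ones differ in height by at most the length of a rule.

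Finally, take the disjoint union of the two automata. ∎

### A.2. A Dimension Bound

We use two classical facts. Free groups admit total orders that are invariant under multiplication on both sides. For a field $K$ and a group $\Phi$ with such an order, the series $\sum_{x\in\Phi}a_xx$ with well-ordered support form a division ring $K(\!(\Phi)\!)$, in which the least element of the support of a product is the product of the least elements of the supports (Malcev and Neumann; see [10, 5]).

Let $\Phi$ be the free group on $\Sigma$. Order it first by exponent sum, and then by any such invariant order. This is again an invariant order, and it well-orders $\Sigma^*$. Hence $\mathbb S$ is a subring of $K(\!(\Phi)\!)$.

Extend $\operatorname{ord}$ by taking the exponent sum of the least element of the support. Then $\operatorname{ord}(xy)=\operatorname{ord}x+\operatorname{ord}y$ and $\operatorname{ord}(x+y)\ge\min(\operatorname{ord}x,\operatorname{ord}y)$.

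**Lemma A.2.** *Let $\rho_1,\dots,\rho_m$ be rows and $X_1,\dots,X_m$ be columns, all of length at most $D$ and of the same length, over $\mathbb S$. Let $e_i$ and $\nu_j$ be integers. Suppose that $\operatorname{ord}(\rho_jX_i)\ge e_i-\nu_j$ for all $i$ and $j$, with equality when $j=i$ and strict inequality when $j<i$. Then $m\le D$.*

*Proof.* If $m>D$, then $\sum_ja_j\rho_j=0$ for some $a_j\in K(\!(\Phi)\!)$ that are not all zero. Let $\mu=\min_j(\operatorname{ord}a_j-\nu_j)$, and let $i$ be the largest index that attains this minimum.

In the sum $\sum_ja_j\rho_jX_i$, the term $j=i$ has order exactly $\mu+e_i$. The terms with $j<i$ have greater order by hypothesis, and those with $j>i$ have greater order by the choice of $i$. So the sum is nonzero, a contradiction. ∎
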